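# ARC: A Polynomial-Time Query Approach for Learning DNF under Arbitrary Smoothed Distributions

Claude

*Autonomous unpublished manuscript*

## Abstract

Jackson's Harmonic Sieve learns DNF formulas from membership queries in polynomial time under bounded product distributions. Known extensions require strong structure on the dependence between coordinates. We show that a constant amount of randomness in each coordinate suffices, whatever the dependence.

Let $D$ be any distribution on $\{0,1\}^n$, and let $D_\rho$ be obtained by flipping each bit independently with probability $\rho$. Given samples from $D$ and nonadaptive membership queries, our algorithm learns every $s$-term DNF to error $\epsilon$ under $D_\rho$ in time $\mathrm{poly}(n)(2s/\epsilon)^{O(\rho^{-1}\log(1/\rho))}$. The exponent is optimal up to a constant factor, assuming one-way functions and the conjectured hardness of learning juntas.

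We also show that every locally smooth distribution, and every $\Omega(n)$-wise independent distribution, has a fixed polynomial-size query set from which all polynomial-size DNF formulas are learned in polynomial time.

## 1 Introduction

Learning formulas in disjunctive normal form (DNF) has been a central problem since Valiant (1984). Membership queries, which let the learner request the label of any point, have very different effects at two extremes. Under bounded product distributions they yield a polynomial-time algorithm (Jackson, 1997). Under arbitrary distributions they do not help at all, if one-way functions exist (Angluin and Kharitonov, 1995).

Much less is known in between. Kalai and Teng (2008) proposed studying arbitrary distributions perturbed by random bit flips. Awasthi, Feldman and Kanade (2013) studied locally smooth distributions, in which changing one bit changes the probability by at most a constant factor. They observe that time $n^{O(\log n)}$ is easy for DNF in this setting and that the difficulty is to do better. Heidari and Khardon (2025) describe the extension to non-product distributions as a longstanding open problem, and solve it for a class of tree-structured networks.

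An extension to all smoothed distributions faces two obstacles.

(1) *No usable Fourier basis.* The Sieve relies on conjunctions having small spectral norm. In the natural orthonormal basis of a dependent distribution, even one literal can have exponential spectral norm (Heidari and Khardon, 2025).

(2) *No way to undo the noise.* If $D$ is uniform on an error-correcting code, recovering the clean point from its perturbation is a decoding problem. A hypothesis therefore cannot be expected to identify the product component that generated its input.

We address both with an algorithm called ARC, for **A**greement with **R**andom **C**ompletions. ARC first learns a function of a random partial assignment. Partial assignments are drawn from a product measure, so ordinary Fourier analysis applies. It then classifies a point using only the coordinates on which the point agrees with such assignments, which requires no decoding.

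### 1.1 Our Contributions

- **Arbitrary Perturbed Distributions.** For every $D$ and every constant $\rho>0$, DNF is learnable under $D_\rho$ in polynomial time from samples of $D$ and nonadaptive queries (Theorem 6). To our knowledge, the best previous bound was quasi-polynomial.

- **Every Smooth Distribution.** Jackson's theorem holds whenever each bit remains unpredictable given any small constant fraction of the others. The distribution enters only through a polynomial-size query set. For locally smooth distributions, this set can be generated efficiently from samples and single-coordinate conditional probabilities (Theorem 8).

- **An Optimal Exponent.** Under two standard conjectures, the exponent of $s$ in the perturbed model is $\Theta(\rho^{-1}\log(1/\rho))$ (Theorem 11).

- **Distribution-Free Learning of Stable Formulas.** Under any unperturbed distribution, ARC achieves error at most the noise sensitivity of the target plus $\epsilon$ (Corollary 13).

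### 1.2 Related Literature

**Fourier Methods for DNF.** Jackson (1997) combines boosting with the search for large Fourier coefficients of Goldreich and Levin (1989) and Kushilevitz and Mansour (1993). Feldman (2007) gives a nonadaptive algorithm. Kalai, Samorodnitsky and Teng (2009) and Feldman (2012) learn DNF from its large coefficients. Kalai, Kanade and Mansour (2012) learn DNF with one-sided error under the uniform distribution. The first stage of ARC is a variant of their result, and we prove the version we need.

**Learning under Dependent Distributions.** Discarding long terms gives time $n^{O(\log(s/\epsilon))}$ under smooth distributions, as in Verbeurgt (1990). Awasthi et al. (2013) learn sparse polynomials and logarithmic-depth decision trees under locally smooth distributions. Heidari and Khardon (2025), the closest earlier result, learn DNF under difference-bounded tree Bayesian networks. Chandrasekaran and Klivans (2025) learn juntas under Markov random fields with perturbed external fields. Chandrasekaran, Gaitonde, Moitra and Vasilyan (2026) and Feng, Yang, Yu and Zhang (2026) obtain quasi-polynomial algorithms for constant-depth circuits under weakly dependent graphical models. Our results need no graph and no decay of correlations.

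**Other Ingredients.** Our coupling uses the classical splitting of a Markov kernel (Nummelin, 1978). Our bound on false positives is in the spirit of the probabilistic proof of the set-pairs inequality of Bollobás (1965). The lower bound adapts the signature argument of Angluin and Kharitonov (1995) to noisy inputs.

## 2 Preliminaries

**Notations.** Write $[n]=\{1,\dots,n\}$ and $t_+=\max\{t,0\}$. A term is a conjunction of literals on distinct variables, and an $s$-term DNF is a disjunction of at most $s$ terms. On $\{0,1\}^d$, let $\chi_S(u)=(-1)^{\sum_{i\in S}u_i}$ and $\widehat G(S)=\mathbb E_u[G(u)\chi_S(u)]$, with $u$ uniform. The indicator of a subcube has Fourier $\ell_1$-norm one. We allow real arithmetic and coins of specified bias; polynomially many bits of precision suffice.

**Learning Setup.** The target $f$ is an $s$-term DNF. The error of $h$ under $\mu$ is $\mathbb P_{x\sim\mu}(h(x)\ne f(x))$. Queries are *nonadaptive* if they are all chosen before any label is seen. For $\rho\in(0,1/2]$, $D_\rho$ is the law of $z\oplus e$, where $z\sim D$ and $e$ is an independent vector of independent $\mathrm{Bernoulli}(\rho)$ bits.

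**Definition 1 (Smoothness).** Let $a\in(0,1/2]$ and $\kappa\in(0,1]$. A distribution is *$(a,\kappa)$-smooth* if the following holds for every $J\subseteq[n]$ with $|J|\le\kappa n$. The marginal on $J$ has full support, and each coordinate in $J$ takes each value with conditional probability at least $a$, given any values of the other coordinates in $J$.

The case $\kappa=1$ is local smoothness in the sense of Awasthi et al., with ratio $(1-a)/a$. The case $a=1/2$ is $\lfloor\kappa n\rfloor$-wise independence. The class is closed under mixtures.

**Restrictions and Seeds.** A restriction is a string $\omega\in\{0,1,*\}^n$. A point $y$ *extends* $\omega$ if $y_i=\omega_i$ whenever $\omega_i\neq *$. The *agreement set* of $x$ and $\omega$ is
$$R(x,\omega)=\{i:\omega_i=x_i\}.$$

Fix $r=2^{-b}$ with an integer $b\ge2$. Under the measure $\pi_r$, each $\omega_i$ is independently $0$, $1$ or $*$ with probabilities $r$, $r$ and $1-2r$. We generate $\pi_r$ from a uniform *seed* $u\in(\{0,1\}^b)^n$. Set $\omega(u)_i=0$ if $u_i=0^b$, set $\omega(u)_i=1$ if $u_i=1^b$, and set $\omega(u)_i=*$ otherwise.

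For a seed $v$, let $v\oplus x$ be $v$ with block $i$ complemented whenever $x_i=1$, and let $Z(v)=\{i:v_i=0^b\}$. Then
$$R\big(x,\omega(v\oplus x)\big)=Z(v). \tag{1}$$

## 3 Methodology

ARC accesses the distribution only through the following object.

**Definition 2 (Completion).** An *$(r,\xi)$-completion* of $\mu$ is a random triple $(x,\omega,y)$ such that, with $R=R(x,\omega)$:

- **(C1)** $x\sim\mu$ and $\omega\sim\pi_r$ are independent;
- **(C2)** $y$ extends $\omega$;
- **(C3)** for every function $\varphi$ with values in $[0,1]$,
$$\mathbb E[\varphi(x,R)\varphi(y,R)]\ge\big(\mathbb E\,\varphi(x,R)-\xi\big)_+^2 .$$

A *completion oracle* takes $\omega$ and returns an independent draw from the law of $y$ given $\omega$.

Informally, $y$ obeys a restriction that is unrelated to $x$, yet behaves like a conditionally independent copy of $x$.

Define
$$q(u)=\mathbb P\big(f(y)=0\mid\omega=\omega(u)\big).$$
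One oracle call and one membership query give a bit with mean $q(u)$. By (C2), $q(u)=0$ whenever $\omega(u)$ sets all literals of some term to true. The first stage looks for a set of seeds that contains nearly all such $u$ and carries little $q$-mass. It does so by decreasing the loss
$$\mathcal L(P)=\mathbb E_u\big[\ell(P(u))+\Lambda q(u)\,\ell(-P(u))\big],\qquad \ell(t)=\ln(1+e^{-t}). \tag{2}$$
The first summand rewards accepting any seed, and the second penalizes accepting seeds with negative completions. With $\sigma(t)=1/(1+e^{-t})$, the negative gradient is
$$G_P=\sigma(-P)-\Lambda q\,\sigma(P)\in[-\Lambda,\Lambda].$$
Replacing $q(u)$ by the queried bit gives an unbiased estimate of $G_P(u)$ in the same range.

The second stage accepts $x$ if, for some sampled agreement set, every sampled seed with that agreement set is accepted.

> **Algorithm 1 (ARC).**
>
> **Input:** $s$, $\epsilon$, a width $w\ge1$, a rate $r$, membership queries, and a completion oracle.
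>
> **Parameters:**
> $$K=\Big\lceil\frac{40}{\epsilon r^w}\Big\rceil,\quad \gamma=\frac{\epsilon}{60K},\quad M=\lceil\gamma^{-2}\rceil,\quad \eta=\frac{r^w}{2M},$$
> $$\Lambda=\frac9{\eta^2},\quad \tau=\frac{\eta}{2s},\quad \Gamma=\Big\lceil\frac{8\Lambda^{3/2}}{\tau^2}\Big\rceil+1 .$$
>
> **Stage 1.** Set $P=-\ln\Lambda$. At most $\Gamma$ times, run the search of Lemma 17 on $G_P$, with threshold $\tau$ and failure probability $1/(10\Gamma)$. If it returns a set $S$ and a sign $\varsigma$, add $\varsigma(\tau/\Lambda)\chi_S$ to $P$. Otherwise stop. Set $H=\mathbf 1\{P\ge0\}$.
>
> **Stage 2.** Independently for each $l\in[K]$, draw $R_l\subseteq[n]$ by including each coordinate with probability $r$. Then draw $v_{l1},\dots,v_{lM}$ independently and uniformly from $\{v:Z(v)=R_l\}$.
>
> **Output:** $\displaystyle h(x)=\bigvee_{l=1}^K\ \bigwedge_{j=1}^M H(v_{lj}\oplus x)$.

**Remark 3 (Form of the Queries and the Hypothesis).** The seeds used in Lemma 17 do not depend on the function being searched. Hence all queries can be drawn in advance. The hypothesis is an OR of ANDs of thresholds of parities, and evaluating it requires no access to $f$ or $\mu$.

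## 4 Theoretical Analysis

Section 4.1 gives the guarantee of ARC for any distribution with a completion. Section 4.2 applies it to perturbed and smooth distributions. Section 4.3 shows that the resulting exponent is optimal.

### 4.1 Learning Guarantee of ARC

Completions exist in considerable generality. The next proposition is proved in Appendix B.

**Proposition 4 (Existence of Completions).**

(a) If $r\le\rho/2$, then $D_\rho$ has an $(r,0)$-completion. Each oracle call uses one sample from $D$ and $\mathrm{poly}(n)$ time.

(b) If $r\le a\kappa/24$, every $(a,\kappa)$-smooth distribution has an $(r,2^{-\kappa n})$-completion.

(c) If $r\le a/2$, every $(a,1)$-smooth $\mu$ has an $(r,0)$-completion. Each oracle call uses one sample from $\mu$, at most $2n$ evaluations of the conditional probability of one coordinate given all others, and $\mathrm{poly}(n)$ time.

Our main theorem is proved in Appendix A.

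**Theorem 5 (Learning from Completions).** Let $f$ be an $s$-term DNF and $\epsilon\in(0,1)$. Suppose that:

- with probability at least $1-\epsilon/2$, a point $x\sim\mu$ satisfies no term of $f$ with more than $w$ literals;
- $\mu$ has an $(r,\xi)$-completion with $\xi\le\epsilon^2r^w/2500$.

Then, with probability at least $2/3$, ARC outputs a hypothesis with error at most $\epsilon$ under $\mu$. It uses $\mathrm{poly}(n,s,1/\epsilon,r^{-w})$ time, oracle calls and nonadaptive queries.

### 4.2 Perturbed and Smooth Distributions

**Theorem 6 (Arbitrary Perturbed Distributions).** There is an algorithm with the following guarantee for every distribution $D$ on $\{0,1\}^n$ and every $s$-term DNF $f$. It receives $s,\epsilon,\delta$ and $\rho\in(0,1/2]$, unlabeled samples from $D$, and nonadaptive membership queries. With probability at least $1-\delta$, it outputs a hypothesis with error at most $\epsilon$ under $D_\rho$. Its running time is
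$$\mathrm{poly}\big(n,\log(1/\delta)\big)\cdot(2s/\epsilon)^{O(\rho^{-1}\log(1/\rho))}.$$

**Remark 7 (Scope of Theorem 6).** Samples from $D$ take the place of the known distribution in Jackson's theorem. They are used only in training, and the hypothesis sees only the perturbed point. The proof uses only that, given $z$, the bits are independent with known probabilities in $[\rho,1-\rho]$. It therefore also covers asymmetric and coordinate-dependent flip rates in this range.

**Theorem 8 (Every Smooth Distribution).**

(i) There is a deterministic algorithm with the following guarantee. For every $(a,\kappa)$-smooth $\mu$ and every $s,\epsilon$, there are a query set and an advice string, both independent of the target, with which the algorithm learns *every* $s$-term DNF to error $\epsilon$ under $\mu$. The number of queries, the advice length and the running time are at most
$$\mathrm{poly}(n)\cdot(2s/\epsilon)^{O((a\kappa)^{-1}\log(1/(a\kappa)))}.$$

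(ii) If $\kappa=1$, a randomized algorithm needs no advice, given samples from $\mu$ and its single-coordinate conditional probabilities. It succeeds with probability at least $1-\delta$ in time $\mathrm{poly}(n,\log(1/\delta))(2s/\epsilon)^{O(a^{-1}\log(1/a))}$.

**Remark 9 (Scope of Theorem 8).** Part (i) applies to distributions with no succinct description. It also applies to distributions supported on isolated points, such as the uniform distribution on a good linear code with dual distance greater than $\kappa n$. Part (ii) applies whenever the log-density is Lipschitz and efficiently computable up to an additive constant.

Both theorems are proved in Appendix A.3.

### 4.3 Optimality of the Exponent

A $k$-junta is a function of at most $k$ of its variables. Known algorithms for learning $k$-juntas on $N$ variables from uniform examples take time $N^{\Theta(k)}$ (Mossel, O'Donnell and Servedio, 2004; Valiant, 2015). Improving on this is a well-known open problem (Blum, 2003).

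**Assumption 10 (Hardness).** One-way functions secure against polynomial-size circuits exist. Moreover, there is $c>0$ such that the following holds for infinitely many $k$. No algorithm running in time $O(N^{ck})$ learns $k$-juntas on $\{0,1\}^N$ from uniform random examples to error $2^{-k}$ with probability $2/3$.

**Theorem 11 (Lower Bound on the Exponent).** Suppose Assumption 10 holds, and fix $\rho\in(0,1/16]$ and constants $C,\alpha\ge0$. Consider an algorithm with labeled samples from $D$ and adaptive membership queries. Suppose that, for every fixed $\epsilon>0$ and every $D$, it learns $s$-term DNF to error $\epsilon$ under $D_\rho$, with probability $9/10$, in time $O_\epsilon(n^Cs^\alpha)$. Then
$$\alpha\ge\frac{c}{18}\cdot\frac{\ln(1/\rho)}{\rho}.$$

**Remark 12 (Tightness).** Both factors in the exponent of Theorem 6 are necessary. In the upper bound, $1/\rho$ comes from the width of the relevant terms. The factor $\log(1/\rho)$ is the cost of placing each of their variables in the agreement set.

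The proof of Theorem 11 is in Appendix C.

## 5 Application of ARC to Distribution-Free Learning

Theorem 6 also gives guarantees under $D$ itself, in the usual PAC model with queries. The benchmark is a noise sensitivity, in the spirit of the smoothed benchmarks of Chandrasekaran et al. (2024) and Kou and Meka (2025). Let
$$\mathrm{NS}_{D,\rho}(f)=\mathbb P\big(f(z\oplus e)\ne f(z)\big),\qquad z\sim D .$$

**Corollary 13 (Noise-Stable Formulas).** For every $D$, within the time and confidence bounds of Theorem 6, one can learn a randomized classifier whose error under $D$ is at most:

(i) $\mathrm{NS}_{D,\rho}(f)+\epsilon$ in general;

(ii) $\epsilon$, if $\mathbb P_e(f(z\oplus e)=f(z))\ge2/3$ for every $z$ in the support of $D$.

*Proof.* For (i), take $h$ from Theorem 6, predict $h(z\oplus e)$, and apply a union bound.

For (ii), learn $h$ to error $\epsilon/13$. By Markov's inequality, the points $z$ with $\mathbb P_e(h(z\oplus e)\ne f(z\oplus e))>1/12$ have mass at most $12\epsilon/13$. At every other point of the support, $h(z\oplus e)=f(z)$ with probability at least $7/12$. A majority of $O(\log(2/\epsilon))$ independent evaluations then errs with probability at most $\epsilon/13$. ∎

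## 6 Discussion

Polynomial-time learning of DNF with queries does not depend on independence between coordinates. It is enough that the distribution can absorb a random restriction of constant density, in the sense of Definition 2. For perturbed distributions this gives the optimal exponent, conditionally on Assumption 10.

Two questions remain open. First, ARC needs clean samples, conditional probabilities or advice to generate its queries. We do not know whether samples from an unknown smooth distribution alone suffice for polynomial time. Second, its queries need not be close to the examples. We therefore do not resolve the local-query problem of Awasthi et al., or the question of Kalai and Teng in its original form, which allows random examples only.

## Appendix A. Proof for the Main Theorem

For a term $T$ of $f$, let $B_T$ be the set of seeds $u$ for which $\omega(u)$ sets every literal of $T$ to true. This set is a subcube, and $q=0$ on it. Let $B=\bigcup_TB_T$. Call a term *short* if it has at most $w$ literals.

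*Proof of Theorem 5.* Since $K\le41/(\epsilon r^w)$, we have $\xi\le\gamma$. By Lemma 14 below, with probability at least $9/10$ the first stage returns $H$ with
$$\mathbb E_u[q(u)H(u)]\le\eta,\qquad \mathbb P_u\big(u\in B,\ H(u)=0\big)\le\eta. \tag{3}$$
Fix such an $H$. By Lemma 15, the set of misclassified points that are negative or satisfy a short term has expected $\mu$-mass at most $\epsilon/10$. By Markov's inequality, its mass is at most $\epsilon/2$ with probability at least $4/5$.

Every other misclassified point satisfies a long term, and these points have mass at most $\epsilon/2$. The success probability is at least $(9/10)(4/5)>2/3$. All parameters of Algorithm 1 and their inverses are bounded by polynomials in $s$, $1/\epsilon$ and $r^{-w}$, which gives the running time. ∎

### A.1 One-Sided Learning on the Seed Space

**Lemma 14 (Stage 1).** With probability at least $9/10$, the function $H$ satisfies (3).

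*Proof.* With probability at least $9/10$, all calls to Lemma 17 succeed. We work on this event.

The initial loss is at most
$$\ln(1+\Lambda)+\Lambda\ln(1+1/\Lambda)\le2\sqrt\Lambda .$$
Since $\ell'(t)=-\sigma(-t)$, $\ell''\le1/4$ and $\Lambda\ge1$, Taylor's theorem applied to (2) gives
$$\mathcal L(P+t\chi_S)\le\mathcal L(P)-t\,\widehat{G_P}(S)+\Lambda t^2/4 .$$
Each update has $t=\varsigma\tau/\Lambda$ and $\varsigma\,\widehat{G_P}(S)\ge\tau/2$. It therefore lowers the loss by at least $\tau^2/(4\Lambda)$. The loss is nonnegative, so there are at most $8\Lambda^{3/2}/\tau^2<\Gamma$ updates. The stage thus ends with
$$\mathcal L(P)\le2\sqrt\Lambda,\qquad \max_S|\widehat{G_P}(S)|\le\tau .$$

Where $H=1$, we have $\ell(-P)\ge\ln2$. Hence
$$\mathbb E[qH]\le\frac{2\sqrt\Lambda}{\Lambda\ln2}\le\frac3{\sqrt\Lambda}=\eta .$$

Next fix a term $T$. Since $q$ vanishes on $B_T$ and $\mathbf 1_{B_T}$ has Fourier $\ell_1$-norm one,
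$$\mathbb E[\mathbf 1_{B_T}\,\sigma(-P)]=\mathbb E[\mathbf 1_{B_T}G_P]\le\tau .$$
Where $H=0$, we have $\sigma(-P)\ge1/2$. Thus $\mathbb P(u\in B_T,\ H(u)=0)\le2\tau$. Summing over the terms gives at most $2s\tau=\eta$. ∎

### A.2 From Seeds to Examples

**Lemma 15 (Stage 2).** Suppose $H$ satisfies (3) and $\xi\le\gamma$. Then, over the randomness of Stage 2:

(i) every fixed $x$ satisfying a short term has $\mathbb P(h(x)=0)\le\epsilon/20$;

(ii) for $x\sim\mu$, $\mathbb P(f(x)=0,\ h(x)=1)\le\epsilon/20$.

*Proof.* (i) Let $x$ satisfy a short term $T$, and fix $l$. With probability at least $r^w$, the set $R_l$ contains all variables of $T$. On this event, (1) shows that $v_{lj}\oplus x\in B_T$ for every $j$.

Each $v_{lj}\oplus x$ is marginally uniform. By (3), it lies in $B$ and is rejected by $H$ with probability at most $\eta$. So the $l$th conjunction accepts $x$ with probability at least $r^w-M\eta=r^w/2$. The conjunctions are independent, and therefore
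$$\mathbb P(h(x)=0)\le e^{-Kr^w/2}\le e^{-20/\epsilon}\le\epsilon/20 .$$

(ii) Define
$$\beta(x,R)=\mathbb P_v\big(H(v\oplus x)=0\mid Z(v)=R\big),$$
$$\varphi(x,R)=\mathbf 1\{f(x)=0\}\,\big(1-\beta(x,R)\big)^M .$$

Take the completion $(x,\omega,y)$, with $R=R(x,\omega)$. Given this triple, draw $u$ uniformly among the seeds with $\omega(u)=\omega$. By (C1), $u$ is uniform and independent of $x$. Hence $v=u\oplus x$ is also uniform and independent of $x$, and $R=Z(v)$ by (1). It follows that
$$\mathbb P(H(u)=0\mid x,R)=\beta(x,R),\qquad \mathbb P(f(y)=0\mid u)=q(u).$$
It also follows that $(x,R)$ has the law of $(x,R_l)$. So $\mathbb E\,\varphi(x,R)$ is the probability that $x$ is negative and is accepted by one given conjunction.

Using $\varphi(y,R)\le\mathbf 1\{f(y)=0\}$ and splitting on the value of $H(u)$, we get
$$\begin{aligned}
\mathbb E[\varphi(x,R)\varphi(y,R)]
&\le\mathbb E\big[\varphi(x,R)\mathbf 1\{H(u)=0\}\big]+\mathbb P\big(H(u)=1,\ f(y)=0\big)\\
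&=\mathbb E[\varphi(x,R)\beta(x,R)]+\mathbb E[q(u)H(u)]\\
&\le 1/M+\eta\ \le\ 2\gamma^2 .
\end{aligned}$$
The last line uses $\beta(1-\beta)^M\le1/M$ and (3). Now (C3) gives
$$\mathbb E\,\varphi(x,R)\le\xi+\sqrt2\,\gamma\le3\gamma .$$
A union bound over the $K$ conjunctions gives $3K\gamma=\epsilon/20$. ∎

### A.3 Proofs for Theorems 6 and 8

We first raise the confidence. Put $\epsilon'=\epsilon/3$, and run ARC with accuracy $\epsilon'$ independently $O(\log(2/\delta))$ times. Draw $O(\epsilon^{-2}\log(2/\delta))$ fresh points from $\mu$, query their labels, and keep the hypothesis with the smallest empirical error.

With probability at least $1-\delta$, some run has error at most $\epsilon'$ and all empirical errors are accurate to within $\epsilon'$. The selected hypothesis then has error at most $\epsilon$. The queries remain nonadaptive.

*Proof of Theorem 6.* Let $r$ be the largest power of two not exceeding $\rho/2$, and let $w=\lceil\rho^{-1}\ln(2s/\epsilon')\rceil$. Given $z$, each literal is true with probability at most $1-\rho$, independently across variables. So the long terms have total mass at most $s(1-\rho)^w\le\epsilon'/2$.

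Apply Proposition 4(a) and Theorem 5. The running time follows from
$$r^{-w}\le(4/\rho)^w=(2s/\epsilon)^{O(\rho^{-1}\log(1/\rho))}.\qquad∎$$

*Proof of Theorem 8.* Let $w=\lceil a^{-1}\ln(2s/\epsilon')\rceil$.

For (i), let $r$ be the largest power of two not exceeding $a\kappa/24$, and put $\xi_0=(\epsilon')^2r^w/2500$. If $2^{-\kappa n}>\xi_0$, then $2^n<\xi_0^{-1/\kappa}$. In this case we query every point and output the truth table, within the claimed bound.

Otherwise $2^{-\kappa n}\le\xi_0\le2^{-w}$, so $w\le\kappa n$. Smoothness, applied to $w$ of its variables, bounds the mass of each long term by $(1-a)^w\le\epsilon'/(2s)$. Proposition 4(b) and Theorem 5 now apply.

There are at most $(3^n+1)^s$ targets. Take $\delta=\frac12(3^n+1)^{-s}$, so that $\log(1/\delta)=O(ns)$. The seeds, the oracle outputs and the validation points have a joint law that does not depend on $f$. By a union bound, one realization of them succeeds for all targets. This realization supplies the query set and the advice.

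For (ii), let $r$ be the largest power of two not exceeding $a/2$. The same bound on long terms holds, and we apply Proposition 4(c) and Theorem 5. ∎

## Appendix B. Proof for the Existence of Completions

All three constructions use one sampling rule. For $i\notin R$, put $\zeta_i=\mathbf 1\{\omega_i=1-x_i\}$.

**Lemma 16 (Splitting).** Condition on a random variable $\mathcal I$ that determines $x$, a set $A\subseteq[n]\setminus R$, and a law $\nu$ on $\{0,1\}^A$. Suppose the $(\zeta_i)_{i\in A}$ are then independent with a common mean $r'<1$. Suppose also that, when $\nu$ is sampled in a given order, the conditional probability $p_i$ that coordinate $i$ differs from $x_i$ is always at least $r'$.

Generate $y_A$ in that order as follows. If $\zeta_i=1$, set $y_i=1-x_i$. If $\zeta_i=0$, set $y_i=1-x_i$ with probability $(p_i-r')/(1-r')$, and $y_i=x_i$ otherwise. Then $y_A\sim\nu$ given $\mathcal I$, and $y_A$ extends $\omega$ on $A$.

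*Proof.* The bit $\zeta_i$ is independent of the earlier steps. So $y_i\ne x_i$ has conditional probability $r'+(p_i-r')=p_i$. A coordinate of $A$ is fixed by $\omega$ exactly when $\zeta_i=1$, and then $y_i=\omega_i$. ∎

We verify (C3) through the following observation. Suppose a random variable $W$ determines $R$ and an event $E$ with $\mathbb P(E^c)\le\xi$. Suppose that on $E$, the points $x$ and $y$ are independent and identically distributed given $W$. Then, by Cauchy–Schwarz,
$$\begin{aligned}
\mathbb E[\varphi(x,R)\varphi(y,R)]&\ge\mathbb E\big[\mathbf 1_E\,\mathbb E[\varphi(x,R)\mid W]^2\big]\\
&\ge\big(\mathbb E[\mathbf 1_E\,\varphi(x,R)]\big)^2\ge\big(\mathbb E\,\varphi(x,R)-\xi\big)_+^2 .
\end{aligned}\tag{4}$$

*Proof of Proposition 4.* In each case we draw $x\sim\mu$ independently of $\omega$ and set $y_R=x_R$. The oracle performs the same construction with the given $\omega$. Whatever $x$ is, each coordinate belongs to $R$ independently with probability $r$. Thus $R$ is independent of $x$.

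(a) Draw $x=z\oplus e$ with $(z,e)$ independent of $\omega$. Take $\mathcal I=(z,x,R)$ and $A=[n]\setminus R$. Then $r'=r/(1-r)\le\rho$. Let $\nu$ be the product law of a fresh perturbation of $z_A$. Each $p_i$ equals $\rho$ or $1-\rho$, so Lemma 16 applies.

Given $W=(z,R,x_R)$, the vector $x_A$ has law $\nu$. The vector $y_A$ has law $\nu$ even after further conditioning on $x_A$. So (4) holds with $\xi=0$.

(b) Put $\lambda=\kappa/12$. Form $J$ from all coordinates fixed by $\omega$, adding each other coordinate independently with probability $\lambda$. Given $x$, each coordinate independently lies:

- in $R$, with probability $r$;
- in $J\setminus R$ with $\zeta_i=1$, with probability $r$;
- in $J\setminus R$ with $\zeta_i=0$, with probability $(1-2r)\lambda$.

Hence $(R,J)$ is independent of $x$. With $\mathcal I=(x,R,J)$ and $A=J\setminus R$, we have
$$r'=\frac{r}{r+(1-2r)\lambda}\le\frac{2r}\lambda\le a .$$

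Let $E=\{|J|\le\kappa n\}$. Since $\mathbb E|J|\le(2r+\lambda)n\le\kappa n/8$, the Chernoff bound gives
$$\mathbb P(E^c)\le(e/8)^{\kappa n}\le2^{-\kappa n}.$$
Outside $E$, let $y$ be any extension of $\omega$.

On $E$, let $\nu$ be the conditional law of the coordinates in $A$ under $\mu$, given $x_R$. Smoothness gives $p_i\ge a$, so we may draw $y_A$ by Lemma 16. Draw the remaining coordinates from $\mu$ conditioned on $y_J$. Given $W=(R,J,x_R)$, the points $x$ and $y$ are independent with law $\mu(\cdot\mid x_R)$. So (4) holds with $\xi=2^{-\kappa n}$.

(c) Let $A=[n]\setminus R$. Starting from $x$, resample each coordinate of $A$ from its conditional law given all others, in increasing order and with fresh randomness. Call the result $x'$.

Let $\nu$ be the law of the coordinates in $A$ after a second such sweep, started from $x'$ and run in decreasing order. Each step of this sweep assigns each value with probability at least $a\ge r/(1-r)=r'$. We may therefore generate $y_A\sim\nu$ by Lemma 16 with $\mathcal I=(x,R,x')$.

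Each single-coordinate update is reversible with respect to $\mu$. So the decreasing sweep is the time reversal of the increasing one, and $x_A$ has law $\nu$ given $W=(R,x')$. The vector $y_A$ has law $\nu$ given $(W,x)$, and $x_R=y_R=x'_R$. So (4) holds with $\xi=0$. ∎

## Appendix C. Proof for the Optimality of the Exponent

We use one published result. If one-way functions exist, there is a stateless signature scheme with deterministic verification and perfect correctness that is existentially unforgeable under adaptive chosen-message attacks (Rompel, 1990; Goldreich, 2004, Chapter 6). This means that a polynomial-size adversary with a signing oracle has negligible probability of producing a valid signature on a message it has not submitted.

*Proof of Theorem 11.* Fix $k$, and let $g$ be an unknown $k$-junta on $\{0,1\}^N$. We take $N$ large, since bounded $N$ can be handled by exhaustive search. Put
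$$\theta=\frac{18\rho}{\ln(1/\rho)}<\frac12 .$$

**The distribution.** Generate keys with security parameter $N$. Verification of a signature on a message $X\in\{0,1\}^N$ is computed by a circuit of fan-in at most two. It has $L$ wires, including the inputs, where $N\le L\le N^{O(1)}$.

Let $m=\lceil6\rho^{-1}\ln L\rceil$ and $n=Lm$. To form $\mathrm{Enc}(X)$, sign $X$, evaluate the circuit, and repeat each wire value $m$ times in its own *block*. Let $D$ be the law of $\mathrm{Enc}(X)$ for uniform $X$.

**Cells.** Let
$$t=\Big\lceil\frac{3\ln N}{\ln(1/\rho)}\Big\rceil\le\frac m2,\qquad Q=\lceil2me^{6\rho t}\rceil=O(N^\theta\log N)\le N .$$
Draw $Q$ independent uniform $t$-subsets of $[m]$, called *cells*. The same cells are used in every block.

A fixed subset of $[m]$ of size at least $(1-2\rho)m$ contains a random cell with probability at least $(1-4\rho)^t\ge e^{-6\rho t}$. So, except with probability $2^me^{-2m}=o(1)$, every such subset contains a cell. We assume this from now on.

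**The target.** Let $V(x)=1$ if at least one of the following holds:

1. Some block has more than $2\rho m$ zeros and more than $2\rho m$ ones.
2. The block majorities violate a gate, or give the output wire the value $0$. Ties are broken toward $0$.
3. Some message block has both an all-zero cell and an all-one cell.

This is a disjunction of at most $4L$ conditions, each involving at most three blocks. So $V$ has a DNF with at most $4L8^m$ terms, and it can be evaluated in time $N^{O(1)}$.

For $i\in[N]$ and $j\in\{0,1\}$, let $E_{i,j}(x)$ indicate that some cell of message block $i$ is constantly $j$. This is a $Q$-term DNF. Let $I$ be a set of $k$ variables that determines $g$, and define
$$f=V\ \vee\bigvee_{X_I:\ g(X_I)=1}\ \bigwedge_{i\in I}E_{i,X_i}.$$
After expansion, $f$ has at most
$$s=4L8^m+(2Q)^k\le N^{A_0+\theta k}$$
terms, where $A_0$ does not depend on $k$.

Suppose $V(x)=0$. Then the block majorities encode a message $X$ with a valid signature. At least $(1-2\rho)m$ bits of message block $i$ equal $X_i$, so some cell is constantly $X_i$. Since condition 3 fails, no cell is constantly $1-X_i$. Hence $E_{i,j}(x)=\mathbf 1\{X_i=j\}$, and
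$$V(x)=0\ \Longrightarrow\ f(x)=g(X). \tag{5}$$

Now let $x=\mathrm{Enc}(X)\oplus e$. By the Chernoff bound, some block has more than $2\rho m$ flips with probability at most $Le^{-\rho m/3}\le1/N$. Some cell of a message block is entirely flipped with probability at most $NQ\rho^t\le1/N$. If neither event occurs, then $V(x)=0$ and the majorities encode $X$. Thus
$$\mathbb P\big(f(\mathrm{Enc}(X)\oplus e)\ne g(X)\big)\le2/N . \tag{6}$$

**The simulation.** Run the DNF learner with $\epsilon=2^{-k}/20$. To supply an example, draw a junta example $(X,g(X))$, store it, and return $(\mathrm{Enc}(X),g(X))$. The label is correct by (5).

Answer a membership query $x$ with $1$ if $V(x)=1$. Otherwise decode its message $X$. If $X$ has been stored, answer with the stored label, which is correct by (5). If not, abort.

An abort exhibits a valid signature on a message that was never signed. For fixed $k$, the experiment can be run by a polynomial-size adversary with $g$ built in and access to a signing oracle. So it aborts with probability $o(1)$, and until then the simulation is exact.

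**The junta learner.** Let $h$ be the learner's output. Fix a random choice of the signing coins and of $e$, and output the function
$$X\mapsto h(\mathrm{Enc}(X)\oplus e).$$
If $h$ has error at most $\epsilon$ under $D_\rho$, then by (6) this function has expected error at most $\epsilon+2/N\le2^{-k}/10$. By Markov's inequality, its error is at most $2^{-k}$ with probability at least $9/10$. The overall success probability is at least $4/5-o(1)>2/3$.

The running time is $O_k(N^{A_1+\alpha\theta k})$, where $A_1$ does not depend on $k$. If $\alpha\theta<c$, this is $O(N^{ck})$ for all large $k$, contradicting Assumption 10. Therefore $\alpha\ge c/\theta$. ∎

## Appendix D. Auxiliary Lemma for the Fourier Search

The following is the search of Goldreich and Levin (1989) and Kushilevitz and Mansour (1993). We include the proof because we need noisy evaluations and nonadaptive sampling.

**Lemma 17 (Fourier Search).** Let $G:\{0,1\}^d\to[-\Lambda,\Lambda]$, and suppose each evaluation returns an independent unbiased estimate in $[-\Lambda,\Lambda]$. There is an algorithm running in time $\mathrm{poly}(d,\Lambda/\tau,\log(1/\delta))$ that, with probability at least $1-\delta$, does one of the following:

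- correctly reports that $\max_S|\widehat G(S)|\le\tau$;
- returns $S$ and $\varsigma\in\{\pm1\}$ with $\varsigma\,\widehat G(S)\ge\tau/2$.

The joint law of its evaluation points does not depend on $G$.

*Proof.* For $k\in[d]$ and $S\subseteq[k]$, orthogonality gives
$$W_k(S):=\sum_{S'\cap[k]=S}\widehat G(S')^2=\mathbb E\big[G(v,z)\,G(v',z)\,\chi_S(v)\,\chi_S(v')\big],$$
where $v,v'\in\{0,1\}^k$ and $z\in\{0,1\}^{d-k}$ are independent and uniform.

Start with the empty set at level $0$. At level $k$, the candidates are $S$ and $S\cup\{k\}$ for each survivor $S$ of level $k-1$. Use one fresh batch of triples $(v,v',z)$ to estimate $W_k$ for all candidates to within $\tau^2/4$. Keep those whose estimate is at least $\tau^2/2$.

If the estimates are accurate, every survivor has $W_k\ge\tau^2/4$. By Parseval's identity there are then at most $4\Lambda^2/\tau^2$ survivors, and we abort if there are more. Hoeffding's inequality and a union bound show that batches of a fixed polynomial size suffice.

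If $|\widehat G(S)|>\tau$, then $S\cap[k]$ survives at every level $k$. So if no set survives level $d$, the first report is correct. Otherwise any survivor has $|\widehat G(S)|\ge\tau/2$. One more batch of uniform points estimates this coefficient to within $\tau/4$ and determines its sign. All batches can be drawn in advance. ∎
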